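# Complete quaternionic Kähler metrics on open manifolds: an h-principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an open $4n$-manifold built from handles of index at most $(4n+3)/9$ carries a complete metric with holonomy $Sp(n)Sp(1)$ if and only if its tangent bundle admits an $Sp(n)Sp(1)$-structure. We also construct such metrics on $TY\otimes\mathbb R^3$ for every manifold $Y$ of dimension at least two, on cotangent bundles of Stein manifolds, and on twisted cotangent bundles of projective manifolds. In particular, every countable finite-dimensional homotopy type occurs, and every countable group is the fundamental group of a complete quaternionic Kähler 8-manifold.

## 1. Introduction

Throughout, $n\ge2$. A Riemannian $4n$-manifold is *quaternionic Kähler* (QK) if its holonomy lies in $Sp(n)Sp(1)$ and its scalar curvature is nonzero.

Locally these metrics are abundant. Ionaş [Io] describes those with $n+1$ commuting Killing fields by a linear system. Borówka and Calderbank [BC, Bo] construct circle-invariant germs along real-analytic Kähler manifolds. The basic global question is which manifolds carry a *complete* QK metric.

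For positive scalar curvature, the LeBrun–Salamon conjecture says that only symmetric spaces do. Proofs have appeared in the recent preprints [OA, HLW]. For negative scalar curvature, the main known examples are:

* the noncompact symmetric spaces and their quotients, and Alekseevsky's homogeneous spaces (see [Be]);
* the deformations of $\mathbb HH^n$ of LeBrun [L] and Biquard [Bq], and Galicki's quotients [Ga];
* the complete c-map metrics [CDS], some of which have quotients with an end of finite volume [CRT, Co];
* Fowdar's metrics on $\mathbb R\times T^3$-bundles over complete hyperkähler manifolds [Fo];
* in dimension four, the self-dual Einstein metrics of Calderbank–Singer on toric resolutions [CS], and of Li–Liu and Chang–Liu on line bundles over surfaces [LL, CL].

All of these live on special manifolds. To my knowledge there was no existence theorem under purely topological hypotheses, and it was not known whether every finitely presented group occurs as a fundamental group.

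Call a metric **full** if it is complete, has negative scalar curvature, and has holonomy exactly $Sp(n)Sp(1)$.

Following [Bq], a metric on the interior of a compact manifold with boundary is **asymptotically quaternionic hyperbolic** (AQH) if near each boundary point it has the form

$$\frac{d\rho^2+\theta_1^2+\theta_2^2+\theta_3^2}{\rho^2}+\frac{\gamma}{\rho}.\tag{1}$$

Here $\rho$ is a boundary defining function, and $\theta_i,\gamma$ are smooth up to the boundary. On the boundary the $\theta_i$ are required to be independent. On their common kernel, $\gamma$ must be positive definite and $d\theta_i=\gamma(I_i\cdot,\cdot)$ for a quaternionic triple $I_i$. This kernel is a *quaternionic contact structure*. The curvature of an AQH metric is asymptotic to that of $\mathbb HH^n$ [Bq, Ch. I].

**Theorem A.** *Let $M$ be a connected $4n$-manifold.*

*(a) Suppose $M$ has an exhausting Morse function with all indices at most $m$, where $9m\le 4n+3$. Then every $Sp(n)Sp(1)$-structure on $M$ is homotopic to the holonomy reduction of a full metric. In particular, $M$ has a complete QK metric if and only if it has an $Sp(n)Sp(1)$-structure.*

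*(b) Suppose $M$ is a vector bundle over a closed manifold of dimension $d\geq2$, where $5d\le4n+3$. Then the same holds, and the metric can be chosen AQH.*

Infinite topological type is allowed in (a).

Theorem A follows from a more precise result. Let $Y$ be a connected manifold of dimension $d\ge2$. Let $P\to Y$ be a principal bundle with group $G=Sp(k)Sp(1)$, where $k\ge 0$ and $G=SO(3)$ if $k=0$. Put

$$Q=P\times_G\mathbb R^3,\qquad E=P\times_G\mathbb H^k,\qquad V=(TY\otimes Q)\oplus E.$$

The total space $V$ has dimension $4n$ with $n=d+k$. Its tangent bundle is the pullback of $\big(TY\otimes(\mathbb R\oplus Q)\big)\oplus E$, a module over the bundle of quaternion algebras $\mathbb R\oplus Q$. This gives $V$ a canonical homotopy class of $Sp(n)Sp(1)$-structures.

**Theorem B.** *The manifold $V$ has a full metric in the canonical class. If $Y$ is closed, the metric can be chosen AQH.*

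**Theorem C.** *Let $X$ be a connected complex manifold of dimension $n$.*

*(a) If $X$ is Stein, the smooth manifold $T^*X$ has a full metric.*

*(b) Let $X$ be projective, $L$ ample, and $\omega_X\in2\pi c_1(L)$ a real-analytic Kähler form. For all large integers $\lambda$, the total space of $T^*X\otimes L^{-\lambda}$ has a full AQH metric of scalar curvature $-4n(n+2)$. Its zero section is totally geodesic and isometric to $(X,\lambda\omega_X)$.*

**Corollary D.** *Every connected countable CW complex of dimension at most $n$ is homotopy equivalent to a $4n$-manifold with a full metric. Every countable group is the fundamental group of such a manifold, in each dimension $4n\ge8$. Every finitely presented group is the fundamental group of a closed quaternionic contact manifold, in each dimension $4n-1\ge15$.*

I do not claim that the range in Theorem A is sharp. The existence of compact QK manifolds that are not locally symmetric remains open in negative scalar curvature.

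**Method.** We start from an incomplete, almost flat hyperkähler tube, form Fowdar's QK extension of it, and take a Galicki–Lawson quotient. The key point is that the zero set of the moment map reaches infinity before it reaches the edge of the tube, so the quotient is complete.

For a circle, this quotient is the HK/QK correspondence [Ha, ACM] in Fowdar's formulation, and it gives Theorem C. Theorem B needs a nonabelian version, which we obtain by coupling to a moduli space of Nahm's equations.

## 2. Complete quotients of incomplete manifolds

Indices $(i,j,l)$ are cyclic permutations of $(1,2,3)$. A hyperkähler triple $\omega_i=g(I_i\cdot,\cdot)$ is regarded as an $\mathbb R^3$-valued form $\omega$.

Let $(N,g,\omega)$ be hyperkähler, not necessarily complete. Let $\tilde N\to N$ be a principal bundle with group $\mathbb R^3$ or $S^1\times\mathbb R^2$, with a connection $\eta$ satisfying $d\eta=\omega$. As in [Fo], consider on $\tilde N\times(0,\infty)$ the almost hyperhermitian structure

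$$\hat g=\frac g\rho+\frac{d\rho^2+|\eta|^2}{\rho^2},\qquad \Omega_i=\frac{\omega_i}\rho+\frac{\eta_i\wedge d\rho+\eta_j\wedge\eta_l}{\rho^2}.$$

With $A=\eta/\rho$ we have

$$\Omega_i=dA_i+A_j\wedge A_l.\tag{2}$$

An almost hyperhermitian structure satisfying (2) is QK, with scalar curvature $-4n(n+2)$ in dimension $4n$; see [Io, Theorem 4].

Let a compact group $K$ act on $\tilde N$, covering isometries of $N$ and rotating $\eta$ through a homomorphism $K\to SO(3)$. Thus $\mathcal L_\xi\eta=\kappa(\xi)\times\eta$ for a linear map $\kappa:\mathfrak k\to\mathbb R^3$. By Cartan's formula, $\mu_\xi=A(\xi)+\kappa(\xi)$ satisfies

$$d\mu_\xi+A\times\mu_\xi=-\iota_\xi\Omega.$$

So $\mu$ is, up to sign, the QK moment map. Its zero set is $\Sigma=\bar\Sigma\cap\{\rho>0\}$, where

$$\bar\Sigma=\{\eta(\xi)=-\rho\,\kappa(\xi)\ \text{ for all }\xi\in\mathfrak k\}\subset\tilde N\times[0,\infty).\tag{3}$$

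Assume that $K$ acts freely on $\bar\Sigma$. The Galicki–Lawson theorem [GL] says that $\Sigma$ is a submanifold, that the orthogonal complement $\mathcal H\subset T\Sigma$ of the orbits is quaternionic, and that $M=\Sigma/K$ is QK for the submersion metric $g_M$. The fundamental forms of $M$ are the pullbacks of the $\Omega_i$ by local sections, so (2) holds on $M$.

**Proposition 1.** *(a) Suppose there is a Lipschitz map from $N$ to a complete Riemannian manifold whose composition with $\bar\Sigma\to N$ is proper. Then $M$ is complete.*

*(b) Suppose $\bar\Sigma$ is a compact submanifold with boundary, with defining function $\rho$. Suppose also that the action of $K$ on $N$ is locally free along the image of $\partial\bar\Sigma$. Then $M$ is AQH.*

*Proof.* (a) Along a path of finite $\hat g$-length in $\Sigma$, the function $\log\rho$ is bounded. Hence the projection of the path to $N$ has finite $g$-length. By properness, the path stays in a compact subset of $\Sigma$. So $\Sigma$ is complete, and hence so is $M$.

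(b) The distribution $\mathcal H$ is the common kernel of the forms

$$\rho\,\hat g(\xi,\cdot)=g(\xi,\cdot)-\kappa(\xi)\cdot\eta.$$

These are smooth on $\bar\Sigma$. On the orbits they give the bilinear form $g(\xi,\xi')+\rho\,\kappa(\xi)\cdot\kappa(\xi')$, which remains positive definite at $\rho=0$. Thus $\mathcal H$ extends smoothly to the boundary as a complement to the orbits.

Using a local section, let $\theta_i$ and $\gamma$ be the tensors on $\bar M=\bar\Sigma/K$ given by $\eta_i|_{\mathcal H}$ and $g|_{\mathcal H}$. Then $g_M$ has the form (1), and $g_0=\gamma+d\rho^2+\sum\theta_i^2$ is a smooth metric on $\bar M$. For $\rho\le1$, every covector $\beta$ satisfies

$$\rho\,|\beta|_{g_0}\le|\beta|_{g_M}\le\rho^{1/2}|\beta|_{g_0}.$$

Since $\mathcal H$ is quaternionic, $\theta_i=\pm d\rho\circ I_i$ in the interior. Let $\beta$ be a combination of $d\rho,\theta_1,\theta_2,\theta_3$ whose coefficients form a constant unit vector. Near the boundary, $|\beta|_{g_M}=|d\rho|_{g_M}\ge\text{const}\cdot\rho$, so $|\beta|_{g_0}\ge\text{const}\cdot\rho^{1/2}$. A smooth form with this lower bound cannot vanish at a boundary point. The four forms are therefore independent there.

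Let $H$ be their common kernel. In the interior, the restrictions of $g$ and $\omega_i$ to the horizontal lift of $H$ are $\rho g_M$ and $\rho\Omega_i$, so they form a hyperhermitian structure. By continuity this remains true on the boundary.

On $\partial\bar\Sigma$ the form $\eta$ annihilates the orbits. So on $\partial\bar M$, the form $\theta$ is the pullback of $\eta$ by the section, and $d\theta$ is the pullback of $\omega$. Finally, on $T\bar\Sigma$ we have

$$\iota_\xi\omega=\kappa(\xi)\times\eta+\kappa(\xi)\,d\rho.$$

Hence orbit components do not contribute to this pullback on $H$, and $d\theta_i|_H=\gamma(I_i\cdot,\cdot)$. ∎

**Remark 2 (holonomy).** A QK manifold is locally irreducible and not Ricci-flat [Be, Ch. 14]. By Berger's theorem, its holonomy is exactly $Sp(n)Sp(1)$ unless it is locally symmetric. An AQH metric has negative sectional curvature near infinity. So a connected AQH manifold containing a flat totally geodesic surface is not locally symmetric.

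## 3. Almost flat analytic metrics

A family $g_\lambda$ of real-analytic metrics on a $d$-manifold is **almost flat** if, for each $\lambda$, each point is the centre of an analytic chart with the following property. For every $R$ and all large $\lambda$, the chart covers the ball of radius $R$ and the metric coefficients extend holomorphically to the ball of radius $R$ in $\mathbb C^d$. They converge there to $\delta_{ab}$ as $\lambda\to\infty$. All of this is required uniformly in the centre.

For Kähler metrics we use holomorphic charts. We require potentials $\Phi(z,\bar z)$, with $\omega=\frac i2\partial\bar\partial\Phi$, whose holomorphic extensions $\Phi(z,w)$ converge in the same sense to $\sum z^aw^a$.

Below, *convergence* always means $C^\infty$ convergence on bounded sets in these charts, uniform in the centre. One large $\lambda$ therefore works at all points.

On a compact manifold, constant rescaling of an analytic metric gives an almost flat family. For noncompact manifolds we use the following lemma.

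**Lemma 3.** *Let $\varepsilon:\mathbb R^N\to(0,1]$ be $\frac1{10}$-Lipschitz. There are a real-analytic function $r$ and constants $c_0,C_0>0$, depending only on $N$, such that $c_0\varepsilon\le r\le C_0\varepsilon$. Moreover, $r$ extends holomorphically to the complex ball of radius $c_0\varepsilon(y)$ about each $y$, with $|dr|\le C_0$.*

*Proof.* For $z\in\mathbb C^N$ with $|z-y|\le\varepsilon(y)/10$, put

$$u(z)=\int_{\mathbb R^N}\varepsilon(e)^{-N-1}\exp\Big(-\frac{(z-e)\cdot(z-e)}{\varepsilon(e)^2}\Big)\,de.$$

The region $|e-y|\le\varepsilon(y)$ contributes $O(1/\varepsilon(y))$. At $z=y$ it contributes at least a constant times $1/\varepsilon(y)$.

Outside this region, $\operatorname{Re}\,(z-e)\cdot(z-e)\ge|y-e|^2/2$, so the integrand is $O(|y-e|^{-N-1})$. This part also contributes $O(1/\varepsilon(y))$.

Thus $u$ is holomorphic, $|u|=O(1/\varepsilon(y))$, and $u(y)\asymp1/\varepsilon(y)$. By Cauchy's estimates, $r=1/u$ has the stated properties. ∎

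**Lemma 4.** *Let $P\to Y$ be a principal bundle with compact group $G$ and fundamental vector fields $V_\xi$. Then $P$ has an almost flat family of complete $G$-invariant metrics with two further properties:*

* *$|V_\xi|\ge\mathrm{const}\cdot\lambda|\xi|$;*
* *in the chart centred at $p$, the field $V_\xi/|V_\xi(p)|$ differs from a constant field by a term converging to zero.*

*Proof.* Realize $Y$ as a closed analytic submanifold of $\mathbb R^N$. Make $P$ analytic by approximating its classifying map. Choose an invariant analytic metric $g_0$ on $P$ that dominates the pullback of the Euclidean metric. It is complete.

There is a positive function $\delta$ on $Y$, locally bounded away from zero, with the following property. In $g_0$-normal coordinates at any $p$ over $y$, the metric, the map $P\to\mathbb R^N$ and the fields $V_\xi$ extend holomorphically to the ball of radius $\delta(y)$. On this ball $|g_0-\mathrm{Id}|\le1$, the map has derivative at most $2$, and $|V_\xi|\le2|V_\xi(p)|$. We may also assume $\delta(y)|\xi|\le|V_\xi(p)|$.

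Choose $\varepsilon$ as in Lemma 3 with $\varepsilon\le\delta$ on $Y$, and set $g_\lambda=\lambda^2r^{-2}g_0$. Multiply the normal coordinates at $p$ by $\lambda/r(y)$. By Cauchy's estimates, $g_0$, $r$ and $V_\xi$ have relative variation $O(1/\lambda)$ on bounded sets in the new coordinates. All the claims follow. ∎

**Lemma 5.** *Every Stein manifold has an almost flat family of complete Kähler metrics with exact Kähler forms.*

*Proof.* Embed $X$ properly in $\mathbb C^N$, and let $\varphi$ be the squared norm. There is a continuous function $\Lambda\ge1$ on $[0,\infty)$ with the following property. Each point $p$ with $\varphi(p)=s$ has a holomorphic chart of radius $1/\Lambda(s)$ in which the Levi form at $p$ is the identity, and in which the second and third derivatives of $\varphi(z,w)$ are bounded by $\Lambda(s)$.

Apply Lemma 3 on $\mathbb R$ to $\varepsilon(s)=\int_s^\infty\delta_0$, where $\delta_0>0$ is small and decays rapidly. Put $\delta(s)=\varepsilon(s)+\sup_{[s-1,s]}\delta_0$. We can make $\delta$ smaller than any given positive continuous function on $[0,\infty)$.

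Let $\chi$ satisfy $\chi'(s)=\int_{-1}^sr^{-2}$. For $s\ge0$,

$$\chi'(s)\ \ge\ C_0^{-2}\int_0^1\frac{d\sigma}{(\varepsilon(s)+\delta(s)\sigma)^2}\ \ge\ \frac{1}{2C_0^2\,\varepsilon(s)\delta(s)}.$$

So we can arrange that $\chi'\ge\Lambda^2$ and $r\chi'\ge\Lambda$.

Take the potential $\lambda\chi(\varphi)$. Its metric dominates the Euclidean one, so it is complete. At $p$ it equals $\lambda(\chi'|dz|^2+r^{-2}|\partial\varphi|^2)$. Normalize it at $p$ by a linear change of coordinates.

Write $\varphi(z,w)=s+\varphi_1+\varphi_2+\varphi_3$, with linear part $\varphi_1$, quadratic part $\varphi_2$ and remainder $\varphi_3$. On bounded sets in the normalized coordinates,

$$\varphi_1=O(r\lambda^{-1/2}),\qquad\varphi_2+\varphi_3=O(r/\lambda),\qquad\lambda\chi'\varphi_3=O(\lambda^{-1/2}).$$

Also $\chi'''=O(r^{-3})$ on a complex disc about $s$ of radius comparable to $r$. Taylor's formula gives

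$$\lambda\chi(\varphi)=\lambda\chi(s)+\lambda\chi'(s)(\varphi_1+\varphi_2)+\tfrac12\lambda r(s)^{-2}\varphi_1^2+O(\lambda^{-1/2}).$$

Discard the polynomial terms depending only on $z$ or only on $w$. What remains is $\sum z^aw^a+O(\lambda^{-1/2})$. ∎

## 4. Hyperkähler tubes of uniform size

Feix [Fe] and Kaledin [Ka] construct hyperkähler germs along Kähler manifolds, and Bielawski [B2] does so along Riemannian manifolds. We need versions with uniform estimates, so we give direct proofs. Both use the following observation.

**Lemma 6.** *Let $\omega_1,\omega_2,\omega_3$ be closed real 2-forms on a $4d$-manifold, pointwise close to a flat hyperkähler triple. Suppose $(c\cdot\omega)^{d+1}=0$ for all $c\in\mathbb C^3$ with $c\cdot c=0$. Then $\omega$ is hyperkähler.*

*Proof.* The kernel of $\omega_j+\sqrt{-1}\,\omega_l$ has complex dimension at least $2d$. It is an eigenspace of the real endomorphism $\omega_l^{-1}\omega_j$, with eigenvalue $-\sqrt{-1}$. Hence $(\omega_l^{-1}\omega_j)^2=-1$. A closed triple with this property is pseudo-hyperkähler, by Hitchin's lemma [Io, Theorem 2]. Its metric is close to the flat one, so it is positive definite. ∎

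**Proposition 7.** *Let $(X,\omega_\lambda)$ be an almost flat Kähler family, and fix $R$. For large $\lambda$, the tube $\{u\in T^*X:|u|<R\}$ has a hyperkähler structure converging to*

$$\omega_1=\tfrac i2(dz\wedge d\bar z+du\wedge d\bar u),\qquad\omega_+:=\omega_2+i\omega_3=dz\wedge du.$$

*The rotation $u\mapsto e^{i\vartheta}u$ preserves $\omega_1$ and multiplies $\omega_+$ by $e^{i\vartheta}$. On the zero section, the metric and $\omega_1$ restrict to the given metric and Kähler form.*

*Proof.* We use the discs of projective superspace [LR]. Work in the Banach algebra of absolutely convergent Fourier series on $|\tau|=1$, and put $\tilde\phi(\tau)=\overline{\phi(-\tau)}$.

Given $(z,v)\in TX$, we seek $\phi=z+\tau v+\psi$, where $\psi$ has only Fourier modes $\ge2$, such that

$$p_a=\frac{\partial\Phi}{\partial z^a}(\phi,\tilde\phi)\quad\text{has no modes below }-1.$$

We have $p=\tilde\phi+\text{(error)}$, and the error tends to zero with all derivatives on bounded sets. The tilde exchanges the modes $\ge2$ with the modes $\le-2$. So for any fixed bounds on $z,v,\psi$, the contraction principle gives a unique solution when $\lambda$ is large. It is smooth in $(z,v)$, and $\psi$ converges to zero.

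A change of chart or potential multiplies $p$ by an invertible matrix holomorphic in the disc and adds a holomorphic term. By uniqueness, the discs are therefore globally defined. We parametrize them by $z$ and the covector $u$ dual to $v$, so that $u=\bar v$ in the flat case.

Let $\delta$ be the exterior derivative in the parameters, and set

$$\varpi(\tau)=\tfrac i2\,\delta\phi^a\wedge\delta p_a=\tfrac i2\,\Phi_{z^aw^b}(\phi,\tilde\phi)\,\delta\phi^a\wedge\delta\tilde\phi^b.$$

This form is closed and globally defined. The first expression shows that it has no modes below $-1$. The second shows that $\overline{\varpi(-\tau)}=\varpi(\tau)$. Therefore

$$\varpi(\tau)=\omega_1-\tfrac i2(\tau^{-1}\omega_++\tau\,\overline{\omega_+})$$

with $\omega_1$ real. These forms converge to the stated flat ones.

The identity $\varpi^{n+1}=0$ holds on the circle, hence for all $\tau\ne0$. The coefficient vectors of $\varpi(\tau)$ cover a dense set of null directions, so Lemma 6 applies.

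Rotating $u$ by $e^{i\vartheta}$ replaces $\phi(\tau)$ by $\phi(e^{-i\vartheta}\tau)$, which gives the transformation rule. At a constant disc the linearized solution is $\delta z+\tau\,\delta v$, which gives the last claim. ∎

**Proposition 8.** *Let $(P,g_\lambda)$ be an almost flat Riemannian family, and fix $R$. For large $\lambda$, the tube $\{x=(x_1,x_2,x_3)\in TP\otimes\mathbb R^3:|x|<R\}$ has a hyperkähler structure converging to*

$$\omega_i=dy\wedge dx_i+dx_j\wedge dx_l.\tag{4}$$

*Isometries of $g_\lambda$ preserve $\omega$. The group $SO(3)$, acting on the factor $\mathbb R^3$, rotates $\omega$ in the standard way.*

*Proof.* Consider the manifold of pairs $(\nu,c)$, where $c=e+ie'$ and $(\nu,e,e')$ is a positive orthonormal frame of $\mathbb R^3$. Let $D$ be the complex vector field on it with $D\nu=c$, $Dc=0$ and $D\bar c=-2\nu$.

On functions of $\nu$, the field $D$ is the $\bar\partial$-operator of $S^2$. On functions of weight one under $c\mapsto e^{i\vartheta}c$, it is the $\bar\partial$-operator of $\mathcal O(2)$, and its kernel consists of the linear functions of $c$. Both operators are onto. Hence $D^2$ maps $C^{2,1/2}(S^2,\mathbb C)$ onto the $C^{0,1/2}$ functions of weight two, with kernel spanned by $1,\nu_1,\nu_2,\nu_3$.

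Given $(y,x)$, we seek a map $q$ from $S^2$ to the complexified chart of the form

$$q=\exp_y(i\,\nu\cdot x+\psi).$$

Here $\psi:S^2\to T_yP\otimes\mathbb C$ is $L^2$-orthogonal to $1,\nu_1,\nu_2,\nu_3$. We require that

$$D^2q^a+\Gamma^a_{bb'}(q)\,Dq^b\,Dq^{b'}=0.\tag{5}$$

In normal coordinates at $y$, the holomorphic Christoffel symbols converge to zero, together with their derivatives in $y$. By the contraction principle, for large $\lambda$ there is a unique solution with $\|\psi\|\le1$. It is smooth in $(y,x)$, and $\psi$ converges to zero.

By uniqueness, the family is equivariant under isometries and under $SO(3)$, and $q(-\nu)=\overline{q(\nu)}$. It is independent of the chart, since the transition maps extend to the complex balls through the exponential maps.

Put $p_a=g_{ab}(q)Dq^b$ and $\varpi=-i\,\delta q^a\wedge\delta p_a$, where $\delta$ is the exterior derivative in $(y,x)$. Equation (5) says that $(q,p)$ obeys Hamilton's equations along $D$, with Hamiltonian $\frac12g^{ab}p_ap_b$. Thus $D\varpi=0$.

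Since $\varpi$ has weight one, $\varpi=c\cdot\omega$ for three closed forms $\omega_i$. They are real, because $p(-\nu,\bar c)=-\overline{p(\nu,c)}$. The form $\varpi$ converges to $(dy+i\nu\cdot dx)\wedge(c\cdot dx)$, which corresponds to (4). Its rank is at most $2\dim P$, so Lemma 6 applies. ∎

## 5. Proof of Theorem C

In case (a), take the metrics of Lemma 5 and let $L$ be trivial. In case (b), take $\omega_\lambda=\lambda\omega_X$. In both cases the unit circle bundle $\Pi$ of $L^{-\lambda}$ has a connection form $\eta_0$ with $d\eta_0=\omega_\lambda$.

Let $\pi:N\to X$ be the tube of Proposition 7 with $R=2$, and let $Z$ generate the fibre rotation. The radial homotopy formula gives a $Z$-invariant form $\beta$ with $\omega_1=\pi^*\omega_\lambda+d\beta$. On $\tilde N=\pi^*\Pi\times\mathbb C$, with coordinate $t$ on $\mathbb C$, put

$$\eta_1=\eta_0+\beta,\qquad\eta_2+i\eta_3=dt-i\,\iota_Z\omega_+.$$

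Then $d\eta=\omega$. Let $K=S^1$ act with weight $1$ on $u$ and on $t$, and with weight $-1$ on the fibres of $\Pi$. This action is free, and its generator has $\kappa=(1,0,0)$. Equations (3) become

$$t=0,\qquad\rho=1-\beta(Z).$$

The function $\beta(Z)$ vanishes on the zero section and has differential $-\iota_Z\omega_1$. It therefore converges to $|u|^2/2$. For large $\lambda$, the set $\{\rho\ge0\}$ meets each fibre of $N$ in a star-shaped closed ball close to $\{|u|\le\sqrt2\}$, and $\rho$ vanishes transversally on its boundary.

Hence $\bar\Sigma/K$ is a closed disc bundle in $T^*X\otimes L^{-\lambda}$, and $M$ is diffeomorphic to that vector bundle. The map $\pi$ is Lipschitz and $\bar\Sigma\to X$ is proper. By Proposition 1, $M$ is complete, and it is AQH if $X$ is compact.

The principal circle action on $\Pi$ descends to an isometric action on $M$ whose fixed set is the zero section. So the zero section is totally geodesic. It carries the metric $\omega_\lambda$, because $\rho=1$ along it.

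For the holonomy, apply the same construction to a flat polarized abelian variety. The result is AQH and contains a flat totally geodesic torus. By Remark 2 its curvature is not parallel. Our metrics converge locally to this model as $\lambda\to\infty$, so for large $\lambda$ they are not locally symmetric. They are therefore full. ∎

## 6. Nahm's equations and the proof of Theorem B

Identify $\mathfrak{sp}(1)$ with $(\mathbb R^3,\times)$, with orthonormal basis $e_1,e_2,e_3$. Write $R_b=\mathrm{Ad}_b\in SO(3)$.

### 6.1. Permuting actions

Suppose $Sp(1)$ acts on a hyperkähler manifold with $b^*\omega=R_b\omega$. Let $Z_i$ be the generators, so that $\mathcal L_{Z_i}\omega=e_i\times\omega$. The forms

$$\alpha_i=\tfrac12(\iota_{Z_l}\omega_j-\iota_{Z_j}\omega_l)$$

satisfy $d\alpha=\omega$ and $b^*\alpha=R_b\alpha$.

Let $f$ be the symmetric part of the matrix $(\alpha_i(Z_j))$. It is equivariant and vanishes at fixed points. Cartan's formula gives

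$$df_{11}=-\iota_{Z_1}\omega_1.\tag{6}$$

Both $\alpha$ and $f$ are additive under products.

Consider the product of the flat structure (4) with $\mathbb H^k$. On $\mathbb H^k$, both the complex structures and $Sp(1)$ act by left multiplication. Writing $v$ for the variable in $\mathbb H^k$, equation (6) gives

$$f=\tfrac12\big(|x|^2I-(\langle x_i,x_j\rangle)\big)+\tfrac14|v|^2I.\tag{7}$$

For a constant vector field $w$ in the $y$-directions, direct substitution gives

$$\alpha_i(w)=-\langle x_i,w\rangle.\tag{8}$$

### 6.2. An auxiliary 8-manifold

Let $B$ be the space of $\mathfrak{sp}(1)$-valued solutions on $(0,1]$ of Nahm's equations

$$T_i'+[T_0,T_i]+[T_j,T_l]=0,$$

with $T_0$ and $T_i-e_i/s$ smooth on $[0,1]$, modulo $Sp(1)$-valued gauge transformations equal to $1$ at both ends. By [Da, B1], $B$ is a hyperkähler 8-manifold for the $L^2$ metric, with

$$\omega_i=\int_0^1\big(dT_0\wedge dT_i+dT_j\wedge dT_l\big)\,ds.$$

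An infinitesimal gauge transformation $u$ acts by $\hat u=([u,T_0]-u',[u,T_i])$. For a solution $\dot T$ of the linearized equations, integration by parts gives

$$\omega_i(\hat u,\dot T)=-\langle u,\dot T_i\rangle\big|_0^1.\tag{9}$$

Let $(a,b)\in Sp(1)\times Sp(1)$ act on $B$ by first rotating $(T_1,T_2,T_3)$ by $R_b$, and then applying a gauge transformation equal to $b$ at $0$ and to $a$ at $1$. This preserves the residue at $0$. The first factor preserves $\omega$, and the second is a permuting action as in §6.1.

For a real symmetric traceless $3\times3$ matrix $S$, let $\wp_S(s)=s^{-2}+O(s^2)$ be the (possibly degenerate) Weierstrass function with $(\wp_S')^2=4\det(\wp_SI-S)$. Put

$$\zeta_S(s)=\frac1s-\int_0^s\big(\wp_S(\sigma)-\sigma^{-2}\big)\,d\sigma.$$

Let $\mathcal U$ be the open set of those $S$ for which $\wp_S$ has no pole in $(0,1]$. Up to its first positive pole, $\wp_S$ is at least the largest eigenvalue of $S$, so it is nonnegative.

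**Lemma 9.** *There is a diffeomorphism $B\cong Sp(1)\times\mathcal U$ under which*

$$(a,b)\cdot(h,S)=(ahb^{-1},R_bSR_b^{-1}),\qquad f=\tfrac12S-\zeta_S(1)\,I.$$

*Proof.* Every solution is obtained uniquely from one with $T_0=0$ by a gauge transformation equal to $1$ at $0$. Let $h$ be the value of this transformation at $1$.

When $T_0=0$, regard the $T_i$ as the rows of a matrix $I/s+W$. The equations become

$$sW'=W^{\mathsf T}-(\operatorname{tr}W)I-s\operatorname{cof}W.$$

The linear part has eigenvalues $1,-1,-2$ on symmetric traceless, skew and scalar matrices respectively. Thus $W(0)=0$, and $W'(0)=-S/2$ for some symmetric traceless $S$.

Two solutions with the same $S$ have a difference $\Delta=O(s^2)$ satisfying $|\Delta|'\le(1/s+\text{const})|\Delta|$ near $0$. So they coincide.

For diagonal $S$, the solution is the Euler top $T_i=(\wp_S-S_{ii})^{1/2}e_i$, continued analytically in $s$. The general case follows by conjugation. Hence $\langle T_i,T_j\rangle=\wp_S\delta_{ij}-S_{ij}$, and the solution is regular on $(0,1]$ exactly when $S\in\mathcal U$. This gives the diffeomorphism and the formula for the action.

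To compute $f$, use representatives with $T_0=0$ near $0$, so that $\dot T_i=O(s)$. The field $Z_1$ is the rotation $(\dot T_2,\dot T_3)=(-T_3,T_2)$ plus $\hat u$, where $u(0)=e_1$ and $u(1)=0$. The boundary terms in (9) vanish. So (6) gives

$$f_{11}=\text{const}+\tfrac12\int_0^1\big(|T_2|^2+|T_3|^2-2s^{-2}\big)\,ds=\text{const}+1-\zeta_S(1)+\tfrac12S_{11}.$$

We find the constant at the point $T=(0,e_i/s)$. There $Z_j=\hat u_j$ with $u_j(0)=0$ and $u_j(1)=-e_j$. By (9), $\omega_3(Z_1,Z_2)=\omega_2(Z_3,Z_1)=-1$. Hence $f_{11}=-1$ at this point, and the constant is $-1$. Equivariance determines the other entries of $f$. ∎

For $x\in\mathbb R^{d}\otimes\mathbb R^3$, let $S(x)$ be the traceless part of $(\langle x_i,x_j\rangle)$. Where $S(x)\in\mathcal U$, define

$$\rho_0(x,v)=\zeta_{S(x)}(1)-\tfrac13|x|^2-\tfrac14|v|^2.$$

For example, $\rho_0=|x|\cot|x|$ when $d=1$ and $k=0$. Completeness rests on the next lemma.

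**Lemma 10.** *For all $d$ and $k$, the set $\mathcal B=\{\rho_0\ge0\}$ is a compact star-shaped ball. The radial derivative of $\rho_0$ is negative along its boundary.*

*Proof.* Fix $(x,v)\ne0$ and put $S=S(x)$. Let $s_*\in(0,\infty]$ be the first positive pole of $\wp_S$. By homogeneity of $\wp$, the function $\rho_0(sx,sv)$ is defined exactly for $s<s_*$, and

$$s^{-1}\rho_0(sx,sv)=\zeta_S(s)-s\big(\tfrac13|x|^2+\tfrac14|v|^2\big).$$

The right side has negative derivative, since $\zeta_S'=-\wp_S\le0$. It tends to $+\infty$ as $s\to0$ and to $-\infty$ as $s\to s_*$. So there is exactly one zero on each ray, and it is simple. By the implicit function theorem it depends smoothly on the direction, and hence is bounded. ∎

### 6.3. Proof of Theorem B

**The data.** Give $P$ the metrics of Lemma 4. Let $\mathcal B$ be the ball of Lemma 10 for the dimensions $(\dim P,k)$. Fix $\epsilon>0$ such that $(1+3\epsilon)\mathcal B$ lies in the domain of $\rho_0$.

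Let $N_1\subset(TP\otimes\mathbb R^3)\times\mathbb H^k$ be the bundle over $P$ whose fibre is the interior of $(1+3\epsilon)\mathcal B$. For large $\lambda$ it is hyperkähler, by Proposition 8. Set

$$N=N_1\times B,\qquad\tilde N=N\times\mathbb R^3,\qquad K=\big(Sp(k)\times Sp(1)\times Sp(1)\big)/\{\pm1\}.$$

An element $(U,a,b)\in K$ acts as follows:

* on $TP\otimes\mathbb R^3$, by $[U,a]\in G$ on $TP$ and by $R_b$ on $\mathbb R^3$;
* on $\mathbb H^k$, by $v\mapsto bvU^{-1}$;
* on $B$, by $(a,b)$;
* on the coordinate $t\in\mathbb R^3$, by $R_b$.

The action on $N$ is free, because it is already free on $P\times Sp(1)$. The last factor of $K$ is a permuting action, and the other two commute with it and preserve $\omega$. So $\eta=dt+\alpha$ satisfies the hypotheses of §2.

Every orbit meets the slice $\{h=1\}$, and the subgroup preserving this slice is $\{a=b\}\cong G$. We solve (3) on the slice.

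**The equations of the last factor.** These are

$$e_j\times t+\alpha(Z_j)=-\rho\,e_j,\qquad j=1,2,3.$$

Their skew part determines $t$ as a smooth function on $N$. Their symmetric part says that $f=-\rho I$ on $N$. Let $f^1$ denote the function $f$ of $N_1$. By Lemma 9, the symmetric part is equivalent to

$$S=-2\big(f^1-\tfrac13(\operatorname{tr}f^1)I\big),\qquad\rho=\zeta_S(1)-\tfrac13\operatorname{tr}f^1.$$

By (7), these two functions on $N_1$ converge to $S(x)$ and $\rho_0$. In particular, $S$ stays in a fixed compact subset of $\mathcal U$. For large $\lambda$, the condition $\rho\ge0$ forces $(x,v)\in(1+\epsilon)\mathcal B$.

**The remaining equations.** These are $\alpha(\xi)=0$ for $\xi$ in the Lie algebra $\mathfrak g$ of the first two factors. Work in the chart centred at $p\in P$, and divide the equation by $|V_\xi(p)|$.

The contributions of $\mathbb H^k$ and $B$ to $\alpha(\xi)$ are $O(|\xi|)$, with all derivatives. By Lemma 4 they tend to zero after the division. By Lemma 4 and (8), the remaining contribution differs from $-\langle x_i,V_\xi\rangle/|V_\xi(p)|$ by a term converging to zero.

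Split $x=x^{\rm hor}+x^{\rm vert}$ orthogonally with respect to the fibres of $P\to Y$. The equations then take the form

$$x^{\rm vert}=\mathcal E_\lambda(p,x,v),\qquad\mathcal E_\lambda\to0.$$

For large $\lambda$ and each $(x^{\rm hor},v)\in(1+2\epsilon)\mathcal B$, there is a unique solution $x^{\rm vert}$. It is smooth and converges to zero. This graph contains all the solutions with $\rho\geq0$.

On the graph, $\rho$ converges to $\rho_0(x^{\rm hor},v)$, which is the function of Lemma 10 for the dimensions $(d,k)$. So $\{\rho\ge0\}$ is a $G$-invariant bundle of closed star-shaped balls over $P$, with defining function $\rho$.

Dividing by $G$ identifies $\bar\Sigma/K$ with a closed disc bundle in $(TY\otimes Q)\oplus E=V$. Thus $M\cong V$, by a radial diffeomorphism equal to the identity near the zero section.

**Completeness.** The projection $N\to P$ is Lipschitz, $P$ is complete, and $\bar\Sigma\to P$ is proper. By Proposition 1, $M$ is complete, and it is AQH if $Y$ is closed.

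**Comparison with the flat model.** Let $M_0$ be the quotient obtained by using flat $\mathbb R^d$ in place of $P$, and only the permuting $Sp(1)$ in place of $K$. By the computation for the last factor, $M_0=\mathbb R^d\times\{\rho_0>0\}$.

In a chart of $P$, restrict the graph above to the linear subspace orthogonal to the orbit at the centre. This gives a local section of $\Sigma\to M$. The pullbacks of the $\Omega_i$ by this section converge to the fundamental forms of $M_0$ on compact subsets. Hence the metrics converge as well.

At $x=0$, $v=0$ in $M_0$, we have $\rho=1$, and the pullbacks of $d\rho$, $dS$ and $\eta$ vanish. There the $\Omega_i$ are the standard forms of $\mathbb H^d\oplus\mathbb H^k$. So along the zero section of $V$, our structure is uniformly close to the canonical one. Since $V$ retracts to its zero section, the two structures are homotopic.

Finally, $M_0/\mathbb Z^d$ is AQH by Proposition 1. The other copy of $Sp(1)$ acts on it isometrically, by $(x,v)\mapsto(R_ax,av)$. The fixed set is a totally geodesic $d$-torus, which is flat by translation invariance. Since $d\ge2$, Remark 2 shows that $M_0$ is not locally symmetric. For large $\lambda$ neither is $M$, so its metric is full. ∎

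## 7. Proofs of Theorem A and Corollary D

We need two standard facts from differential topology. The second is a form of Mazur's stable equivalence theorem [Ma]. We include proofs because infinite type is allowed.

**Lemma 11.** *Let $m\ge1$. Every connected countable CW complex of dimension at most $m$ is homotopy equivalent to a parallelizable open $2m$-manifold with an exhausting Morse function whose indices are at most $m$.*

*Proof.* Attach one handle and an outer collar for each cell in turn, maintaining a stable framing.

The attaching map of a $j$-cell can be deformed into the boundary, because the dual handles have index at least $m\ge j$. It can be embedded there, because $2(j-1)<2m-1$. Its normal bundle is stably trivial of rank $2m-j\ge j$, hence trivial. Since $\pi_{j-1}O(2m-j)\to\pi_{j-1}O$ is onto, some normal framing allows the stable framing to extend over the handle.

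The union is open and stably parallelizable, hence parallelizable. ∎

**Lemma 12.** *Let $V$ and $M$ be manifolds of the same dimension, greater than $2d+1$, each exhausted by compact handlebodies with handles of index at most $d$. Let $\Psi:TV\to TM$ be a fibrewise isomorphism covering a homotopy equivalence. Then $\Psi$ is homotopic, through fibrewise isomorphisms, to the differential of a diffeomorphism.*

*Proof.* Let $W$ denote a compact codimension-zero handlebody with handles of index at most $d$. A *marking* of an immersion $e:W\to M$, with $W\subset V$, is a homotopy between $de$ and $\Psi$. A marking of an immersion $e:W\to V$, with $W\subset M$, is a homotopy between the identity and $\Psi\circ de$. The inverse of a marked embedding is naturally marked.

By the Smale–Hirsch theorem [EM], the space of marked immersions of $W$ is weakly contractible. By general position, an immersion or a path of immersions can be made injective on a $d$-dimensional spine of $W$. It is then injective on a neighbourhood of the spine, and $W$ shrinks into that neighbourhood by an isotopy. So the space of marked embeddings of $W$ is nonempty and path connected.

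By isotopy extension and homotopy extension, a marked embedding of $W$ therefore extends, with its marking, to any larger handlebody of the same kind.

Start with any marked embedding, and alternately extend it and its inverse over the terms of the two exhaustions. The union is a diffeomorphism $V\to M$ with a global marking. ∎

**Proof of Theorem A.** In case (a) we may assume $m\ge1$. Put $d=2m$. Lemma 11 gives a $d$-manifold $Y$ and a homotopy equivalence $h:Y\to M$. In case (b), let $h:Y\to M$ be the zero section and put $m=d$.

In both cases $Y$ has the homotopy type of an $m$-complex, and the hypotheses give

$$2\le d\le n,\qquad m\le4(n-d)+3.$$

The given structure makes $h^*TM$ a Euclidean module of rank $n$ over a bundle of quaternion algebras $\mathbb R\oplus Q$. The isometric module embeddings

$$TY\otimes(\mathbb R\oplus Q)\longrightarrow h^*TM$$

are the sections of a bundle with fibre $Sp(n)/Sp(n-d)$. This fibre is $(4(n-d)+2)$-connected, so a section exists.

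Let $E$ be the orthogonal complement of the image. The pair $(Q,E)$ is associated to a principal $Sp(n-d)Sp(1)$-bundle. For $V=(TY\otimes Q)\oplus E$ we obtain a structure-preserving fibrewise isomorphism $TV\to TM$ covering a homotopy equivalence.

Both $V$ and $M$ are exhausted by handlebodies with handles of index at most $d$, and $2d+1<4n$. By Lemma 12, there is a diffeomorphism $V\to M$ carrying the canonical class to the given one. Theorem B finishes the proof. ∎

**Proof of Corollary D.** Apply Lemma 11 with $m=n$. The resulting $2n$-manifold is almost complex and has handles of index at most $n$. For $n\ge3$ such a manifold admits a Stein structure [El]. For $n=2$ it is homeomorphic to a Stein surface [Go]. Theorem C(a) now gives the first claim.

The second claim follows by taking a presentation complex.

For the third, realize the group as $\pi_1(Y)$ for a closed 4-manifold $Y$, and apply Theorem B with $k=n-4$. The boundary at infinity is a quaternionic contact manifold. It is a sphere bundle over $Y$ with simply connected fibre, so it has the same fundamental group as $Y$. ∎
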